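\documentclass[11pt]{amsart}
\usepackage[left=1.3in,right=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}
\newtheorem{Lm}{Lemma}[section]
\newtheorem{Prop}[Lm]{Proposition}
\newtheorem{Def}[Lm]{Definition}
\newtheorem{Rk}[Lm]{Remark}
\newtheorem{Conjecture}{Conjecture}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\title[Singularities in a self-gravitating gas]{Improbability of singularities in a large self-gravitating gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study $N$ Newtonian point masses in a smooth trap in $\R^3$, with no softening of the force. The initial positions and velocities are drawn independently from an isothermal equilibrium which is stable in the sense of Antonov. We prove that, with probability tending to one, the solution has no singularity, forms no hard binary and keeps its density profile during any time $o(N^2)$. Here $N^2$ is the time predicted in stellar dynamics for the first hard binary to appear. We also show that the fluctuations obey the linearized Vlasov--Poisson equation. The result is a large $N$ counterpart of the conjecture that singularities have measure zero. It does not settle that conjecture for any fixed $N$.
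\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Statement of the main result}
Consider $N$ bodies of mass $1/N$ with positions $Q_i\in\R^3$ and velocities $v_i$. They attract each other by Newton's law and are held together by an external potential $\Phi$. Put $z_i=(Q_i,v_i)$, $r_{ij}=|Q_i-Q_j|$ and $W(x,y)=1/|x-y|$. The motion is given by the Hamiltonian
\begin{equation}\label{eq:H}
H=\sum_i\left(\frac{|v_i|^2}{2}+\Phi(Q_i)\right)-\frac1N\sum_{i<j}W(Q_i,Q_j).
\end{equation}
We assume that $\Phi$ is smooth, has bounded second derivatives, and satisfies $\Phi(x)\ge c|x|-C$ with $c>0$. The harmonic trap is an example. In these units a body crosses the system in time of order one. The Kepler energy of a pair is
\[
h_{ij}=\frac{|v_i-v_j|^2}{4}-\frac{1}{Nr_{ij}}.
\]

\begin{Def}
An {\bf isothermal equilibrium} at inverse temperature $\beta>0$ is a probability density
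\[
f(x,v)=\mathrm{const}\cdot\exp(-\beta e(x,v)),\qquad e(x,v)=\frac{|v|^2}{2}+\Phi(x)-\varphi(x),
\]
where $\rho=\int f\,dv$ and $\varphi(x)=\int W(x,y)\rho(y)\,dy$ is bounded. It is {\bf stable} if there is $\kappa\in(0,1)$ such that
\begin{equation}\label{eq:stable}
\beta\iint W(x,x')g(z)g(z')f(z)f(z')\,dz\,dz'\le(1-\kappa)\int g^2f
\end{equation}
for all $g\in L^2(f)$ with $\int gf=\int gef=0$.
\end{Def}

Condition \eqref{eq:stable} says that the second variation of the entropy at fixed mass and energy is negative definite. This is the criterion of Antonov \cite{An}.

From now on $f$ is a stable isothermal equilibrium and the initial condition has the law $\PP=f^{\otimes N}$. We write $C^1_b$ for the space of $C^1$ functions which are bounded together with their first derivatives.

\begin{Thm}\label{ThMain}
Given $\psi\in C^1_b(\R^3)$ and $\eps>0$, there are positive constants $C,M,\gamma$ with the following property. For all $N$ and all $T\ge0$, with probability at least
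\[
1-C\left(\frac{1+T}{N^2}\right)^{\gamma},
\]
the solution of \eqref{eq:H} has no singularity on $[0,T]$, and at every time in $[0,T]$
\begin{itemize}
\item[(a)] all mutual distances exceed $N^{-3}$;
\item[(b)] all pairs have $h_{ij}>-2M$, and all triples have $r_{ij}+r_{jk}+r_{ki}>20/N$;
\item[(c)] $\left|\frac1N\sum_i\psi(Q_i)-\int\psi\rho\right|\le\eps$.
\end{itemize}
\end{Thm}

The second theorem describes the motion to the next order. For a function $\Psi$ on $\R^6$ let
\[
\zeta^N_t(\Psi)=\frac1{\sqrt N}\sum_i\left(\Psi(z_i(t))-\int\Psi f\right).
\]
The adjoint of the Vlasov--Poisson equation linearized at $f$ is
\begin{equation}\label{eq:adj}
\begin{gathered}
\partial_t\Psi+v\cdot\nabla_x\Psi-\nabla(\Phi-\varphi)\cdot\nabla_v\Psi+\mathcal T\Psi=0,\\
\mathcal T\Psi(y)=\int\nabla_xW(x,y)\cdot\nabla_v\Psi(x,v)f(x,v)\,dx\,dv.
\end{gathered}
\end{equation}

\begin{Thm}\label{ThFluct}
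Fix $T>0$, and let $\Psi_t$, $0\le t\le T$, be the solution of \eqref{eq:adj} with given $\Psi_T\in C^1_b(\R^6)$. Then $\zeta^N_T(\Psi_T)-\zeta^N_0(\Psi_0)\to0$ in probability as $N\to\infty$.
\end{Thm}

The central limit theorem applies to $\zeta^N_0$. Hence the fluctuation field converges, in the sense of finite dimensional distributions, to a Gaussian solution of the linearized Vlasov--Poisson equation.

\begin{Rk}
Stable equilibria exist. For small $\beta$ the equation for $\varphi$ is a contraction on a ball of $L^\infty$, and $\beta W$ has Hilbert--Schmidt norm less than one on $L^2(\rho)$. The theorems make no such smallness assumption. They hold whenever \eqref{eq:stable} does.
\end{Rk}

\begin{Rk}
The time $N^2$ is much longer than the two-body relaxation time $N/\log N$ of stellar dynamics, so the theorem covers a regime with many strong binary encounters. The classical theory of three-body encounters \cite{He,GH} predicts that the first hard binary forms after a time of order $N^2$. We therefore expect the exponent $2$ to be optimal, but we do not prove this.
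\end{Rk}

\subsection{Motivations}
\subsubsection{Singularities of the $N$-body problem}
A solution can cease to exist by a collision or by a non-collision singularity. Singularities of the second kind were constructed by Xia \cite{Xi} for five bodies, by Xue and Dolgopyat \cite{XD} for two bodies and two fixed centers, and by Xue \cite{Xu} for four bodies in the plane. In all these examples a binary contracts without bound and gives its energy to a body that travels faster and faster. The following problem opens Simon's list \cite{Si} and is recalled as Conjecture 2 in \cite{XD}.

\begin{Conjecture}\label{Con}
For every $N$, the initial conditions of singular solutions form a set of measure zero.
\end{Conjecture}

Saari proved this for collisions \cite{Sa1}, and in full for $N=4$ \cite{Sa2}. Fleischer and Knauf \cite{FK} treated collisions for a wide class of potentials by estimating the flux through small surfaces. Quaschner \cite{Qu} treats singularities which split into collapsing clusters and subsystems of at most four bodies. For non-collision singularities these results are confined to few interacting bodies. Theorem \ref{ThMain} works at the other end. It bounds the probability of all singularities for every large $N$, by showing that the binary which would drive them is unlikely to form.

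\subsubsection{Statistical mechanics of gravitating systems}
The Gibbs measure of \eqref{eq:H} has infinite mass, because $e^{\beta/(Nr)}$ is not integrable at $r=0$. If the potential is softened and the softening is then removed, the canonical ensemble collapses \cite{Ki}. Nevertheless the isothermal states which pass Antonov's test are believed to be long lived; see \cite{An,LW,Ch}. Theorem \ref{ThMain} derives this from Newton's equations.

\subsubsection{The mean field limit}
For smooth forces the Vlasov equation and its fluctuations were derived by Braun and Hepp \cite{BH}, and long time stability was studied by Caglioti and Rousset \cite{CR}. The derivations for singular forces that we know require a singularity weaker than the Newtonian one \cite{HJ,BDJ} or a cutoff \cite{LP}. Barr\'e, Hauray and Jabin \cite{BHJ} use the invariant Gibbs measure of a singular repulsive system. We do not know an earlier result like Theorem \ref{ThMain} or Theorem \ref{ThFluct} for the attractive Newtonian force without cutoff.

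\subsection{What remains open}
Our result falls short of Conjecture \ref{Con} in two ways. For fixed $N$ the probability of a singularity is shown to be small, not zero. Moreover, we need the trap and equilibrium initial data. Once a hard binary has formed, the Gibbs measure favors its further contraction, and the method gives no more information.

\subsection{Plan of the paper}
Section \ref{ScMain} defines a safe region of the phase space and derives Theorem \ref{ThMain} from two lemmas. Section \ref{ScGibbs} estimates the Gibbs measure on this region. The two lemmas are proved in Sections \ref{ScInit} and \ref{ScFlux}, and Theorem \ref{ThFluct} in Section \ref{ScFluct}. The appendix contains an approximation of the Newtonian kernel and the two probabilistic inequalities that we quote.

\section{Proof of the main theorem}\label{ScMain}
\subsection{Idea of the proof}
The Gibbs measure is invariant even though it is infinite. We restrict it to a region $\cD$ in which there is no hard binary, no triple encounter and no concentration of mass. Orbits in $\cD$ may have strong binary encounters. We show that the restricted measure has bounded mass, uniformly in $N$, and that its flux through the boundary of $\cD$ is $O(N^{-2})$. Most of the law $\PP$ is dominated by this measure, so a typical orbit stays in $\cD$ for a time of order $N^2$.

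Several ideas are borrowed. Restricted ensembles were used to describe metastability by Penrose and Lebowitz \cite{PL}. Invariant measures were used to exclude blowup by Lanford \cite{La} and Bourgain \cite{Bo}. The distinction between soft and hard binaries comes from stellar dynamics \cite{He}. Lemma \ref{LmShort} is an exponential moment bound of the type introduced by Jabin and Wang \cite{JW}, and a martingale approach to such bounds appears in \cite{LLN}.

\subsection{The invariant measure}
The density $\rho$ is bounded and decays exponentially. For a symmetric kernel $A(x,y)$ let
\[
\tilde A(x,y)=A(x,y)-\int A(x,\cdot)\rho-\int A(\cdot,y)\rho+\iint A\rho\rho,
\qquad
\cU[A]=\frac1N\sum_{i<j}\tilde A(Q_i,Q_j).
\]
Thus $\tilde A$ has mean zero in each variable. Put $\tilde e=e-\int ef$ and
\[
\cU=\cU[W],\qquad \cE=\sum_i\tilde e(z_i),\qquad b=\frac1N\sum_i\varphi(Q_i)-\int\varphi\rho .
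\]
Then $|b|\le\|\varphi\|_\infty$, and expanding $\cU$ gives
\begin{equation}\label{eq:Hdec}
H-\EE H=\cE-\cU+b.
\end{equation}
Consequently the measure
\begin{equation}\label{eq:nu}
d\nu=e^{\beta(\cU-b)}\,d\PP
\end{equation}
is a constant multiple of $e^{-\beta H}\prod dz_i$. It is preserved by the flow wherever the flow is defined.

\subsection{Splitting of the potential}
We first fix the constants
\begin{equation}\label{eq:const}
\begin{gathered}
p=1+\frac\kappa6,\qquad \frac1p+\frac2q=1,\qquad K=2\|\varphi\|_\infty+2+24q,\qquad M=3K+5,\\
\lambda_0=\max(1,2\beta q),\qquad B=\lambda_0(K+2),\qquad A_0=4\lambda_0^2e^{2B},\\
\sigma=\min\left(\frac17,\ \frac{\kappa}{2\beta},\ \frac1{16\sqrt{A_0}}\right).
\end{gathered}
\end{equation}

\begin{Lm}\label{LmSplit}
There is a map $u\in C^1_b(\R^3,\R^m)$, whose last component is $c_0\psi$ with $c_0>0$, such that the kernels $W_0(x,y)=u(x)\cdot u(y)$ and $R=W-W_0$ satisfy
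\[
-\sigma\le R\le W+\sigma,\qquad \sup_x\|R(x,\cdot)\|_{L^2(\rho)}\le\sigma.
\]
\end{Lm}
This lemma is proved in Appendix \ref{AppKernel}. Put $\tilde u=u-\int u\rho$ and $S=\sum_i\tilde u(Q_i)$. Then
\begin{equation}\label{eq:U0}
-C\le\cU[W_0]=\frac1{2N}\Big(|S|^2-\sum_i|\tilde u(Q_i)|^2\Big)\le\frac{|S|^2}{2N}.
\end{equation}
Next we fix a small $\eta\in(0,c_0\eps/2)$. Further upper bounds on $\eta$, which depend only on $f$ and $u$, are imposed in Section \ref{SSLong}. The letters $C,c$ denote positive constants that may depend on all these choices, but not on $N$, $T$ or the parameter $L$ below. We assume that $N$ is large, since for bounded $N$ Theorem \ref{ThMain} holds with a large $C$.

Call a pair {\bf close} if $r_{ij}\le1/N$. Take a smooth function $w$ which is constant near $0$, equals $1/s$ for $s\ge1$, and satisfies $1\le w(s)\le\min(2,1/s)$ on $(0,1]$. Let
\[
W_N(x,y)=Nw(N|x-y|),\qquad R_N=W_N-W_0.
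\]
The difference $W-W_N$ is nonnegative and vanishes for $|x-y|\ge1/N$. Its integral in one variable against $\rho$ is $O(N^{-2})$, and its norm in $L^2(\rho)$ is $O(N^{-1/2})$. Therefore
\begin{equation}\label{eq:Uclose}
-C\le\cU[W-W_N]\le C+\sum_{\text{close pairs}}\frac1{Nr_{ij}}.
\end{equation}
For large $N$ we also have $-\sigma\le R_N\le W_N+\sigma$ and $\sup_x\|R_N(x,\cdot)\|_{L^2(\rho)}\le2\sigma$. The three centering terms add up to at most $6\sigma$ in absolute value, so
\begin{equation}\label{eq:RN}
-1\le\tilde R_N\le W_N+1,\qquad \sup_x\|\tilde R_N(x,\cdot)\|_{L^2(\rho)}\le8\sigma.
\end{equation}

\subsection{The safe region}
Let $\theta$ be a smooth nondecreasing function with $\theta=0$ on $(-\infty,0]$ and $\theta=1$ on $[1,\infty)$. The truncated potential at the $i$-th body is
\[
\varphi_i=\frac1N\sum_{j\ne i}W_N(Q_i,Q_j).
\]
We add a tidal term to the energy of a pair. With $\bar Q=(Q_i+Q_j)/2$, set
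\begin{gather*}
\tau_{ij}=-\frac1N\sum_{k\ne i,j}\big(W_N(Q_i,Q_k)+W_N(Q_j,Q_k)-2W_N(\bar Q,Q_k)\big),\\
\hat h_{ij}=h_{ij}+\theta(2-Nr_{ij})\,\tau_{ij}.
\end{gather*}
Without this term we would lose a factor $\log N$ in the time. Now let $\Lambda=\Lambda_1+\dots+\Lambda_6$, where
\begin{align*}
\Lambda_1&=\sum_{i<j<k}\theta\big(21-N(r_{ij}+r_{jk}+r_{ki})\big),&
\Lambda_2&=\theta\Big(\sum_{i<j}\theta(2-Nr_{ij})-2\Big),\\
\Lambda_3&=\sum_{i<j}\theta(2-N^3r_{ij}),&
\Lambda_4&=\sum_i\theta(\varphi_i-K),\\
\Lambda_5&=\theta\left(\frac{|S|}{\eta N}-1\right),&
\Lambda_6&=\sum_{i<j}\theta(-\hat h_{ij}-M).
\end{align*}
The function $\Lambda$ is $C^1$ away from collisions. The {\bf safe region} is $\cD=\{\Lambda<1\}$.

\begin{Lm}\label{LmD}
The following properties hold on $\cD$.
\begin{itemize}
\item[(a)] Every triple has $r_{ij}+r_{jk}+r_{ki}>20/N$. If $r_{ij}\le2/N$, then $r_{ik},r_{jk}>8/N$ for $k\ne i,j$. In particular the pairs with $r_{ij}\le2/N$ are disjoint.
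\item[(b)] There are at most two close pairs, and all distances exceed $N^{-3}$.
\item[(c)] $\varphi_i<K+1$ for all $i$, and $|S|<2\eta N$.
\item[(d)] $h_{ij}>-2M$ for all pairs. If $\hat h_{ij}\le-M$, then $r_{ij}\le1/(2N)$.
\end{itemize}
\end{Lm}
\begin{proof}
In each term of $\Lambda$ the argument of the outer $\theta$ is less than $1$. Together with the triangle inequality this gives (a), (b) and (c). If $r_{ij}\le2/N$, then by (a) every point of the segment $[Q_i,Q_j]$ is at distance at least $\frac34r_{ik}$ from $Q_k$. Hence (c) gives $|\tau_{ij}|\le3(K+1)=M-2$. Thus $|\hat h_{ij}-h_{ij}|\le M-2$ for all pairs. Since $\hat h_{ij}>-M-1$, we get $h_{ij}>-2M$. Finally $\hat h_{ij}\le-M$ implies $h_{ij}\le-2$, and so $Nr_{ij}\le1/2$.
\end{proof}

\subsection{Main ingredients}
For $1\le L\le\sqrt N$ define
\[
\cD_L=\cD\cap\{|H-\EE H|\le L\sqrt N\},\qquad
\cG_L=\cD_L\cap\{\Lambda=0\}\cap\{\cU\ge-L^2\}.
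\]

\begin{Lm}\label{LmInit}
$1-\PP(\cG_L)\le C\big(N^{-1}+e^{-cL^2}\big)$.
\end{Lm}
The proof is given in Section \ref{ScInit}.

\begin{Lm}\label{LmFlux}
Let $\dot\Lambda$ be the derivative of $\Lambda$ along the flow. Then
\[
\int_{\cD_L}|\dot\Lambda|\,d\nu\le Ce^{CL^2}N^{-2}.
\]
\end{Lm}
The proof is given in Section \ref{ScFlux}.

\subsection{End of the proof}
On $\cD$ the mutual distances are bounded below, and $\nabla\Phi$ grows at most linearly. So a solution starting in $\cD$ exists up to and including the first time $t^*$ at which $\Lambda=1$. If there is no such time, it exists forever and we put $t^*=\infty$. By Lemma \ref{LmD}, statements (a)--(c) of Theorem \ref{ThMain} hold for $t<t^*$. For (c) we use the last component of $S$ and the inequality $2\eta<c_0\eps$.

An orbit which starts in $\cG_L$ and has $t^*\le T$ satisfies $\int_0^{t^*}|\dot\Lambda|\,dt\ge1$. For each $t$, the time $t$ map sends $\cG_L\cap\{t^*>t\}$ injectively into $\cD_L$, because $H$ is conserved, and it preserves $\nu$. By Fubini's theorem and Lemma \ref{LmFlux},
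\[
\nu(\cG_L\cap\{t^*\le T\})\le T\int_{\cD_L}|\dot\Lambda|\,d\nu\le Ce^{CL^2}TN^{-2}.
\]
By \eqref{eq:nu} we have
\begin{equation}\label{eq:dom}
\PP\le Ce^{\beta L^2}\nu\quad\text{on }\cG_L.
\end{equation}
Put $\delta=(1+T)/N^2$, and count initial conditions outside $\cD$ as having $t^*=0$. Lemma \ref{LmInit} now gives
\[
\PP(t^*\le T)\le C\big(\delta^{1/2}+e^{-cL^2}+e^{C_1L^2}\delta\big)
\]
for some constant $C_1$. Choose $L$ by $e^{(C_1+c)L^2}=1/\delta$. We may assume that $\delta$ is small enough for $L\ge1$, since otherwise there is nothing to prove. Also $L=O(\sqrt{\log N})$. Theorem \ref{ThMain} follows with $\gamma=\min\big(\frac12,\frac c{C_1+c}\big)$. \qed

\section{The Gibbs measure on the safe region}\label{ScGibbs}
We treat separately the three terms in
\[
\cU=\cU[R_N]+\cU[W_0]+\cU[W-W_N].
\]

\subsection{The remainder}
For $I\subset\{1,\dots,N\}$ let $\cU_I[R_N]$ be the part of $\cU[R_N]$ which involves only bodies from $I$. Let $E_I$ be the event that
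\[
\frac1N\sum_{j\in I\setminus\{i\}}W_N(Q_i,Q_j)\le K+1\quad\text{for all }i\in I.
\]
It depends only on the bodies in $I$, and it contains $\cD$.

\begin{Lm}\label{LmShort}
For every $I$ and every $0\le\lambda\le\lambda_0$,
\[
\EE\big[\one_{E_I}e^{\lambda\cU_I[R_N]}\big]\le2,\qquad \EE\big[e^{-\lambda\cU_I[R_N]}\big]\le2.
\]
\end{Lm}
\begin{proof}
Take $I=\{1,\dots,n\}$ and write $\cU_I[R_N]=\sum_{l\le n}X_l$, where
\[
X_l=\frac1N\Sigma_l(Q_l),\qquad \Sigma_l=\sum_{j<l}\tilde R_N(\cdot,Q_j)\in L^2(\rho).
\]
Given $Q_1,\dots,Q_{l-1}$, the variable $X_l$ has mean zero and variance $V_l=N^{-2}\|\Sigma_l\|^2$. By \eqref{eq:RN} we have $\lambda X_l\le B$ on $E_I$, and $-\lambda X_l\le B$ everywhere.

For all real $y$ we have $e^y\one_{y\le2B}\le1+y+e^{2B}y^2$. So for either sign the conditional expectation of
\[
\exp(\pm2\lambda X_l-A_0V_l)\,\one_{\pm\lambda X_l\le B}
\]
is at most $(1+A_0V_l)e^{-A_0V_l}\le1$. Hence the product of these factors over $l$ has expectation at most $1$. By the Cauchy--Schwarz inequality, each of the two expectations in the lemma is at most $\big(\EE\exp(A_0\sum_lV_l)\big)^{1/2}$.

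Put $V_l=0$ for $n<l\le N$. By convexity,
\[
\EE\exp\Big(A_0\sum_lV_l\Big)\le\frac1N\sum_{l=1}^N\EE\exp(A_0NV_l).
\]
The vector $\Sigma_l$ is a sum of at most $N$ independent centered vectors of norm at most $8\sigma$. Inequality \eqref{eq:Pin} and the choice of $\sigma$ give
\[
\PP(NV_l\ge y)\le2e^{-y/(128\sigma^2)}\le2e^{-2A_0y}.
\]
Hence $\EE\exp(A_0NV_l)\le3$, and the lemma follows.
\end{proof}

\subsection{The finite rank part}\label{SSLong}
This is where stability and conservation of energy are used. Choose $a\in\R^m$ so that
\[
Y(x,v)=\tilde u(x)-a\,\tilde e(x,v)
\]
is orthogonal to $\tilde e$ in $L^2(f)$.

\begin{Lm}\label{LmCov}
For every unit vector $\omega\in\R^m$ we have $\beta\int(\omega\cdot Y)^2f\le1-\kappa/2$.
\end{Lm}
\begin{proof}
The function $g=\omega\cdot Y$ is orthogonal to $1$ and $e$. Therefore $\|g\|^2=\omega\cdot\int guf$, with the norm taken in $L^2(f)$. The kernel $R$ has operator norm at most $\sigma$, so \eqref{eq:stable} gives
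\[
\|g\|^4\le\left|\int guf\right|^2=\iint W_0\,g(z)g(z')f(z)f(z')\,dz\,dz'\le\left(\frac{1-\kappa}\beta+\sigma\right)\|g\|^2.
\]
It remains to use $\beta\sigma\le\kappa/2$.
\end{proof}

The vector $Y$ is centered and has an exponential moment. By Lemma \ref{LmCov} and Taylor's formula, we can choose $\eta$ so small that $3\eta|a|\le\kappa/24$ and
\begin{equation}\label{eq:mgf}
\log\int e^{p\,\xi\cdot Y}f\le\frac{p^2|\xi|^2}{2\beta}\left(1-\frac\kappa3\right)\qquad\text{for }|\xi|\le3\beta\eta.
\end{equation}

Divide $\cD_L$ into {\bf cells} indexed by $\bk\in\mathbb Z^m$, according to the integer parts of the components of $S/\sqrt N$. In the cell $\bk$ we have $|S/\sqrt N-\bk|\le\sqrt m$. By Lemma \ref{LmD}(c), only cells with $|\bk|\le3\eta\sqrt N$ occur. To such a cell we attach
\[
\xi=\frac{\beta\bk}{\sqrt N},\qquad s=\xi\cdot a,\qquad \beta'=\beta+s.
\]
Note that $|s|\le\beta\kappa/24$, so $\beta/2\le\beta'\le2\beta$.

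\begin{Lm}\label{LmCell}
In the cell $\bk$,
\begin{equation}\label{eq:cell}
\frac{d\nu}{d\PP}\le A_\bk\;\prod_ie^{\xi\cdot Y(z_i)}\;\cdot\;e^{\beta'\cU[R_N]}\prod_{\text{close pairs}}e^{\beta'/(Nr_{ij})},
\end{equation}
where $A_\bk$ is a constant such that, for every set $I$ of bodies,
\begin{equation}\label{eq:Gamma}
A_\bk\Big\|\prod_{i\in I}e^{\xi\cdot Y(z_i)}\Big\|_{L^p(\PP)}\le\Gamma_\bk:=C\exp\left(CL|\bk|-\frac{\beta\kappa}{24}|\bk|^2\right).
\end{equation}
\end{Lm}
\begin{proof}
On $\cD_L$ we have $1\le\exp\big(|s|L\sqrt N-s(H-\EE H)\big)$. Multiply \eqref{eq:nu} by this inequality and use \eqref{eq:Hdec}. We get
\[
\frac{d\nu}{d\PP}\le C\exp\big(CL|\bk|+\beta'\cU-s\cE\big).
\]
In the cell,
\[
\frac{|S|^2}{2N}\le\frac{\bk\cdot S}{\sqrt N}-\frac{|\bk|^2}2+\frac m2
\qquad\text{and}\qquad
\frac{|S|^2}{2N}\le|\bk|^2+m.
\]
In $\beta'\cU[W_0]\le(\beta+|s|)|S|^2/(2N)$ we apply the first bound to the term with $\beta$ and the second to the term with $|s|$. This gives
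\[
\beta'\cU[W_0]-s\cE\le\sum_i\xi\cdot Y(z_i)-\beta\left(\frac12-\frac\kappa{24}\right)|\bk|^2+C.
\]
Together with \eqref{eq:Uclose}, this proves \eqref{eq:cell} with
\[
A_\bk=C\exp\left(CL|\bk|-\beta\Big(\frac12-\frac\kappa{24}\Big)|\bk|^2\right).
\]
By \eqref{eq:mgf}, the norm in \eqref{eq:Gamma} is at most $\exp\big(\frac\beta2p(1-\frac\kappa3)|\bk|^2\big)$. Since $p(1-\frac\kappa3)\le1-\frac\kappa6$, we obtain \eqref{eq:Gamma}.
\end{proof}

Completing the square in $\Gamma_\bk$, we find
\begin{equation}\label{eq:sum}
\sum_\bk\Gamma_\bk\le Ce^{CL^2},\qquad \sum_{|\bk|\ge\eta\sqrt N/2}\Gamma_\bk\le Ce^{CL^2-cN}.
\end{equation}

\subsection{Close pairs}
The last product in \eqref{eq:cell} is exponentially large near a collision. The lower bound on the energy of a pair reduces it to an integrable power of the distance.

For $k$ points of $\R^3$, let $\cB_k$ be the product of $1/(Nr_{ij})$ over the close pairs among them if these pairs are disjoint, and let $\cB_k=0$ otherwise. An empty product equals $1$. Let $\cV$ stand for any one of the functions $1+|v_l|$, $1\le l\le N$.

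\begin{Prop}\label{PrInt}
Let $1\le L\le\sqrt N$.
\begin{itemize}
\item[(a)] If $0\le k\le6$ and $g\ge0$, then
\[
\int_{\cD_L}\cV\,g(Q_1,\dots,Q_k)\,d\nu\le Ce^{CL^2}\int g\,\cB_k\prod_{i=1}^ke^{-\beta\Phi(x_i)/2}\,dx_i.
\]
\item[(b)] If an event $E$ depends only on the positions, then
\[
\int_{\cD_L\cap E}\cV\,d\nu\le Ce^{CL^2}N^4\,\PP(E)^{1/q}.
\]
For $E=\{|S|\ge\eta N\}$ the integral is at most $Ce^{CL^2}N^4e^{-cN}$.
\item[(c)] Let $\cD_L^0$ be the part of $\cD_L$ with no close pair. For any function $F$ on the phase space,
\[
\int_{\cD_L^0}|F|\,d\nu\le Ce^{CL^2}\|F\|_{L^q(\PP)}.
\]
\end{itemize}
\end{Prop}
\begin{proof}
For (c), apply H\"older's inequality with exponents $p,q,q$ to \eqref{eq:cell}. The first factor is bounded by \eqref{eq:Gamma}. The second is bounded by Lemma \ref{LmShort}, since $q\beta'\le\lambda_0$. Then sum over the cells using \eqref{eq:sum}.

For (a) and (b) we first integrate over the velocities, in a given cell and at given positions. Let $\mathcal M_\beta$ be the Maxwellian density at inverse temperature $\beta$. Then
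\[
e^{\xi\cdot Y(x,v)}\mathcal M_\beta(v)=F_\bk(x)\mathcal M_{\beta'}(v),\qquad
F_\bk(x)=\int e^{\xi\cdot Y(x,v)}\mathcal M_\beta(v)\,dv.
\]
By Jensen's inequality, \eqref{eq:Gamma} remains true with $F_\bk(Q_i)$ in place of $e^{\xi\cdot Y(z_i)}$. Also $F_\bk\rho\le Ce^{-\beta\Phi/2}$.

We discard all restrictions on the velocities except $h_{ij}>-2M$ for the close pairs. There are at most two such pairs and they are disjoint. For one of them put $y=1/(Nr_{ij})\ge1$. Its relative velocity $\mathsf v$ is independent of its mean velocity, and has density proportional to $e^{-\beta'|\mathsf v|^2/4}$. Polar coordinates give
\[
e^{\beta'y}\int_{|\mathsf v|^2/4>y-2M}(1+|\mathsf v|)\,e^{-\beta'|\mathsf v|^2/4}\,d\mathsf v\le Cy.
\]
So after the velocities are integrated, the measure $\cV\,d\nu$ in the cell is bounded by
\begin{equation}\label{eq:pos}
CA_\bk\,\cB_N\,e^{\beta'\cU[R_N]}\prod_iF_\bk(Q_i)\rho(Q_i)\,dQ_i,
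\end{equation}
restricted to positions which satisfy parts (a)--(c) of Lemma \ref{LmD}.

On these positions $\cB_N\le N^4$. H\"older's inequality, used as above, gives the first claim in (b). If $|S|\ge\eta N$, only cells with $|\bk|\ge\eta\sqrt N/2$ occur, and the second claim follows from \eqref{eq:sum}.

To prove (a), split the integral according to the list of close pairs. Let $J$ consist of the bodies $1,\dots,k$ and the members of these pairs, so that $|J|\le10$, and let $I$ be its complement. By \eqref{eq:RN} and Lemma \ref{LmD}(c),
\[
\cU[R_N]\le\cU_I[R_N]+|J|(K+2).
\]
Of the restrictions involving the bodies in $I$ we keep only $E_I$. We integrate over these bodies by H\"older's inequality, \eqref{eq:Gamma} and Lemma \ref{LmShort}. Including the constant $A_\bk$, this gives a factor $C\Gamma_\bk$. Each body in $J$ is left with a density at most $Ce^{-\beta\Phi/2}$, which is bounded and integrable.

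It remains to integrate out the bodies of $J\setminus\{1,\dots,k\}$. We have
\begin{equation}\label{eq:N3}
\int_{|x|\le2/N}\max\left(1,\frac1{N|x|}\right)dx\le CN^{-3}.
\end{equation}
So each close pair not contained in $\{1,\dots,k\}$ contributes a factor $CN^{-3}$. There are at most $N^2$ choices for such a pair, and at most two such pairs. The sum over the lists therefore costs only a bounded factor. Summing over the cells proves (a).
\end{proof}

\section{The initial condition}\label{ScInit}
\begin{Lm}\label{LmTail}
$\PP(\max_i\varphi_i>K)\le CN^{-12q}$.
\end{Lm}
\begin{proof}
Let $\ell=\frac12\log N$, so that $e^{\ell W_N/N}\le N$. Where $W\le N/\ell$ we have $e^{\ell W_N/N}-1\le2\ell W/N$. The remaining region is a ball of radius $\ell/N$. Hence for every $x$,
\[
\int\big(e^{\ell W_N(x,y)/N}-1\big)\rho(y)\,dy\le\frac{2\ell\|\varphi\|_\infty}N+\frac{C\ell^3}{N^2}.
\]
Conditioning on $Q_1$ and using independence, we get $\EE e^{\ell\varphi_1}\le CN^{\|\varphi\|_\infty}$. The probability in the lemma is thus at most $CN^{1+\|\varphi\|_\infty-K/2}$, which equals $CN^{-12q}$ by \eqref{eq:const}.
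\end{proof}

\begin{proof}[Proof of Lemma \ref{LmInit}]
The probability that some pair has $r_{ij}\le21/N$ is $O(N^2\cdot N^{-3})$. Outside this event $\Lambda_1,\Lambda_2,\Lambda_3$ and $\Lambda_6$ vanish. By Lemma \ref{LmTail}, $\PP(\Lambda_4>0)=O(1/N)$. By Chebyshev's inequality, $\PP(\Lambda_5>0)=O(1/N)$.

Since $W\in L^2(\rho\otimes\rho)$ and the terms of $\cU$ are orthogonal, $\EE\,\cU^2\le C$. Therefore
\[
\PP\big(|\cU-b|>L\sqrt N/2\big)\le C/N.
\]
The function $\tilde e$ has an exponential moment, so Chernoff's bound gives
\[
\PP\big(|\cE|>L\sqrt N/2\big)\le2e^{-cL^2}\qquad\text{for }L\le\sqrt N.
\]
By \eqref{eq:Hdec}, these two estimates control $H-\EE H$.

Finally, \eqref{eq:U0} and \eqref{eq:Uclose} give $\cU\ge\cU[R_N]-C$. The second bound in Lemma \ref{LmShort}, with $\lambda=1$, yields $\PP(\cU<-L^2)\le Ce^{-L^2}$.
\end{proof}

\section{The flux through the boundary}\label{ScFlux}
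In this section we prove Lemma \ref{LmFlux}. We bound each $|\dot\Lambda_n|$ on $\cD$ by a sum of terms, each of which is a function of the positions times a single factor $\cV$. We then apply Proposition \ref{PrInt} and the symmetry of $\nu$ and $\cD_L$ under permutations of the bodies. The common factor $Ce^{CL^2}$ is omitted from all the bounds.

\subsection{Close encounters}
$\bullet$ {\bf The term $\Lambda_1$.} Each of the $O(N^3)$ triples contributes at most $CN$ times the sum of its three speeds, and only when its perimeter is at most $21/N$. The integral of $\cB_3$ over this set in Proposition \ref{PrInt}(a) is $O(N^{-6})$. The total is
\[
N^3\cdot N\cdot N^{-6}=N^{-2}.
\]

$\bullet$ {\bf The term $\Lambda_2$.} Its derivative vanishes unless at least three pairs have $r_{ij}<2/N$. By Lemma \ref{LmD}(a) these pairs are disjoint, and their members form no other close pair. So $|\dot\Lambda_2|$ is at most a sum, over $O(N^6)$ choices of three disjoint pairs, of $CN$ times the relative speed of the first pair times the indicator of this event. By \eqref{eq:N3} the total is
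\[
N^6\cdot N\cdot N^{-9}=N^{-2}.
\]

$\bullet$ {\bf The term $\Lambda_3$.} Each pair contributes at most $CN^3(|v_i|+|v_j|)$, and only when $r_{ij}\le2N^{-3}$. The total is
\[
N^2\cdot N^3\int_{|x|\le2N^{-3}}\frac{dx}{N|x|}\le CN^{-2}.
\]

\subsection{Concentration of mass}
$\bullet$ {\bf The term $\Lambda_4$.} Since $|\nabla W_N|\le CN^2$, we have
\[
|\dot\Lambda_4|\le CN^2\,\one_{\max_i\varphi_i>K}\sum_l|v_l|.
\]
By Proposition \ref{PrInt}(b) and Lemma \ref{LmTail}, the total is $N^3\cdot N^4\cdot N^{-12}$.

$\bullet$ {\bf The term $\Lambda_5$.} We have $|\dot\Lambda_5|\le C\,\one_{|S|\ge\eta N}\sum_l|v_l|$. By Proposition \ref{PrInt}(b), the total is $N^5e^{-cN}$.

\subsection{Formation of a hard binary}
It remains to estimate $\Lambda_6$. By Lemma \ref{LmD}(d), a pair contributes only when $r_{ij}\le1/(2N)$. Near such a state $\hat h_{ij}=h_{ij}+\tau_{ij}$, and by Lemma \ref{LmD}(a) we may replace $W_N$ by $W$ in $\tau_{ij}$.

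Put $V_k(x)=-W(x,Q_k)/N$, $V=\sum_{k\ne i,j}V_k$ and $\bar v=(v_i+v_j)/2$. The mutual attraction of the pair conserves $h_{ij}$. Hence
\[
\dot h_{ij}=-\frac12(v_i-v_j)\cdot\big(\nabla(V+\Phi)(Q_i)-\nabla(V+\Phi)(Q_j)\big).
\]
On the other hand, $\tau_{ij}=V(Q_i)+V(Q_j)-2V(\bar Q)$, so
\begin{align*}
\dot\tau_{ij}={}&\frac12(v_i-v_j)\cdot\big(\nabla V(Q_i)-\nabla V(Q_j)\big)\\
&+\sum_{k\ne i,j}(\bar v-v_k)\cdot\big(\nabla V_k(Q_i)+\nabla V_k(Q_j)-2\nabla V_k(\bar Q)\big).
\end{align*}
The first differences of $\nabla V$ cancel in the sum. The second differences are bounded by Taylor's formula, since the segment $[Q_i,Q_j]$ stays at distance at least $\frac34r_{ik}$ from $Q_k$. Using also the bound on the second derivatives of $\Phi$, we obtain
\begin{equation}\label{eq:hdot}
\left|\frac{d\hat h_{ij}}{dt}\right|\le Cr_{ij}(|v_i|+|v_j|)+\frac{Cr_{ij}^2}{N}\sum_{k\ne i,j}\frac{|v_i|+|v_j|+|v_k|}{r_{ik}^4}.
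\end{equation}
By \eqref{eq:N3}, the first term of \eqref{eq:hdot}, summed over the pairs, contributes
\[
N^2\cdot N^{-1}\cdot N^{-3}=N^{-2}.
\]
In the second term $r_{ij}^2/N\le N^{-3}$ and $r_{ik},r_{jk}>8/N$. Summed over the triples, it contributes
\[
N^3\cdot N^{-3}\cdot N^{-3}\int_{|x|>8/N}\frac{dx}{|x|^4}\le CN^{-2}.
\]
This completes the proof of Lemma \ref{LmFlux}, and hence of Theorem \ref{ThMain}. \qed

\section{Fluctuations}\label{ScFluct}
Here we prove Theorem \ref{ThFluct}. We use the safe region constructed with $\psi=0$ and $\eps=1$. The constants may now depend on $T$ and $\Psi_T$.

\subsection{The linearized equation}
Since $\rho$ is bounded and integrable, $\nabla\varphi$ is bounded. Then $\nabla\rho$ is bounded and integrable, and $\varphi$ has bounded continuous second derivatives. So the flow of the one-body Hamiltonian $e$ acts boundedly on $C^1_b(\R^6)$ for bounded times. Integrating by parts first in $v$ and then in $x$, we get
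\[
\mathcal T\Psi(y)=-\beta\int W(x,y)\,v\cdot\nabla_x(\Psi f)\,dx\,dv.
\]
This is the potential of a bounded integrable density. Hence $\mathcal T$ is a bounded operator on $C^1_b$. Duhamel's formula gives a unique solution of \eqref{eq:adj}, which is bounded in $C^1_b$ on $[0,T]$.

For $z=(x,v)$ and $z'=(x',v')$ put
\[
G_t(z,z')=\nabla_xW(x,x')\cdot\nabla_v\Psi_t(z).
\]
Then $|G_t|\le C|x-x'|^{-2}$. The mean of $G_t$ in $z'$ is $\nabla\varphi\cdot\nabla_v\Psi_t(z)$, and its mean in $z$ is $\mathcal T\Psi_t(x')$. Both are bounded. Let $\tilde G_t$ be obtained from $G_t$ by subtracting these two means and adding the total mean.

Since $f$ is invariant under the one-body flow, $\frac d{dt}\int\Psi_tf=-\int(\mathcal T\Psi_t)f$. The equations of motion and \eqref{eq:adj} now give
\begin{equation}\label{eq:zeta}
\frac d{dt}\zeta^N_t(\Psi_t)=\mathcal R_t+O(N^{-1/2}),\qquad
\mathcal R_t=N^{-3/2}\sum_{i\ne j}\tilde G_t(z_i,z_j).
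\end{equation}

\subsection{The quadratic remainder}
\begin{Lm}\label{LmRem}
For fixed $L$ we have $\int_{\cD_L}|\mathcal R_t|\,d\nu=O(N^{-1/6})$, uniformly in $t\in[0,T]$.
\end{Lm}
\begin{proof}
Let $d=N^{-2/3}$. Split $G_t$ into a near part, supported on $|x-x'|<d$, and a far part. Center each part separately, so that $\mathcal R_t=\mathcal R^{near}+\mathcal R^{far}$.

The means of the near part are $O(d)$. On $\cD$ all distances exceed $N^{-3}$. So Proposition \ref{PrInt}(a), with $k=0$ and $k=2$, gives
\[
\int_{\cD_L}|\mathcal R^{near}|\,d\nu\le CN^{1/2}\left(d+\int_{N^{-3}<|x|<d}\max\Big(1,\frac1{N|x|}\Big)\frac{dx}{|x|^2}\right)\le CN^{-1/6}.
\]

The centered far part is bounded by $Cd^{-2}=CN^{4/3}$. Its norm in $L^2(f)$ in either variable is at most $Cd^{-1/2}=CN^{1/3}$. By \eqref{eq:GLZ}, $\|\mathcal R^{far}\|_{L^q(\PP)}\le CN^{-1/6}$. Proposition \ref{PrInt}(c) then bounds its integral over $\cD_L^0$.

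On $\cD_L\setminus\cD_L^0$ there is a close pair, so
\[
|\mathcal R^{far}|\le CN^{-3/2}\sum_{k<l}\sum_{i\ne j}\one_{r_{kl}\le1/N}\big(1+r_{ij}^{-2}\one_{r_{ij}\ge d}\big).
\]
There are at most $N^4$ terms. By Proposition \ref{PrInt}(a) and \eqref{eq:N3}, each has integral $O(N^{-3})$. The total is $O(N^{-1/2})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThFluct}]
Fix $L$ and let $\cG=\cG_L\cap\{t^*>T\}$. The orbits starting in $\cG$ stay in $\cD_L$ up to time $T$. By \eqref{eq:dom}, \eqref{eq:zeta}, the invariance of $\nu$ and Lemma \ref{LmRem},
\[
\EE\big[\one_{\cG}\,|\zeta^N_T(\Psi_T)-\zeta^N_0(\Psi_0)|\big]=O(N^{-1/6}).
\]
By Lemma \ref{LmInit} and the bound on $\PP(t^*\le T)$ in Section \ref{ScMain}, the complement of $\cG$ has probability at most $Ce^{-cL^2}+o(1)$. Let first $N\to\infty$ and then $L\to\infty$.
\end{proof}

\appendix
\section{Auxiliary results}
\subsection{Finite rank approximation}\label{AppKernel}
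\begin{proof}[Proof of Lemma \ref{LmSplit}]
Let $\mathsf G_s(x)=(4\pi s)^{-3/2}e^{-|x|^2/4s}$ be the heat kernel. Then
\[
W(x,y)=4\pi\int_0^\infty\!\!\int_{\R^3}\mathsf G_{s/2}(x-z)\,\mathsf G_{s/2}(y-z)\,dz\,ds.
\]
Let $W^{(n)}$ be the same integral restricted to $1/n\le s\le n$ and $|z|\le n$. The kernels $W^{(n)}$ are nonnegative and increase to $W$. The functions
\[
x\mapsto\|(W-W^{(n)})(x,\cdot)\|_{L^2(\rho)}
\]
are continuous and vanish at infinity, because $\rho$ is bounded and integrable and $|x|^{-2}$ is locally integrable. They decrease to zero pointwise. By Dini's theorem they are uniformly less than $\sigma/3$ for some $n$.

A sufficiently fine Riemann sum approximates $W^{(n)}$ within $\sigma/3$, uniformly on $\R^3\times\R^3$. Such a sum has the form $u(x)\cdot u(y)$, where the components of $u$ are Gaussians. Append to $u$ the component $c_0\psi$, with $c_0>0$ so small that $c_0^2\|\psi\|_\infty^2\le\sigma/3$. The resulting $W_0$ is within $2\sigma/3$ of $W^{(n)}$, and both claims follow.
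\end{proof}

\subsection{Two inequalities}
Let $X_1,\dots,X_n$ be independent centered random vectors in a separable Hilbert space, with $\|X_j\|\le\alpha$. By \cite[Theorem 3.5]{Pi},
\begin{equation}\label{eq:Pin}
\PP\big(\|X_1+\dots+X_n\|\ge y\big)\le2\exp\left(-\frac{y^2}{2n\alpha^2}\right).
\end{equation}

Let $z_1,\dots,z_N$ be independent with density $f$, and let $G(z,z')$ have mean zero in each variable. Suppose that $|G|\le\alpha_\infty$, and that the $L^2(f)$ norm of $G$ in either variable, with the other variable fixed, is at most $\alpha_2$. Then for $q\ge2$,
\begin{equation}\label{eq:GLZ}
\Big\|\sum_{i\ne j}G(z_i,z_j)\Big\|_{L^q}\le C_q\,(N\alpha_2+\alpha_\infty).
\end{equation}
This is a special case of the moment inequality for canonical $U$-statistics of order two in \cite[Section 3]{GLZ}, applied to the symmetrized kernel after decoupling \cite{PM}.

\end{document}
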